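\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Qbar}{\overline{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\bf F}}
\newcommand{\PP}{{\bf P}}
\newcommand{\HH}{{\rm H}}
\newcommand{\an}{{\rm an}}

\begin{document}

\title[Elliptic surfaces over number fields]
{Simply connected elliptic surfaces over number fields
without rational or elliptic multisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
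We show that every simply connected minimal surface of Kodaira dimension one is deformation
equivalent to a surface over a number field with only finitely many rational curves.
We also give an explicit simply connected elliptic surface over $\Q$ whose rational points
are Zariski dense, although all of its rational and elliptic curves lie in fibers.
It follows that a variety with dense rational points need not be connected by chains of
rational curves and images of abelian varieties. The results are unconditional.
\end{abstract}

\maketitle

{\bf Contents}
\begin{itemize}
\item[\S \ref{intro}] Introduction \hfill \pageref{intro}
\item[\S \ref{prelim}] Preliminaries \hfill \pageref{prelim}
\item[\S \ref{genus}] Genera of multisections \hfill \pageref{genus}
\item[\S \ref{torsors}] Construction of torsors \hfill \pageref{torsors}
\item[\S \ref{dense}] Surfaces with dense rational points \hfill \pageref{dense}
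\end{itemize}

\section{Introduction}\label{intro}

The surfaces in this paper are smooth, projective and of characteristic $0$.
A curve on a surface over a number field means an integral curve defined over $\C$,
and its genus is the genus of its normalization. Our purpose is to answer two questions.
\begin{enumerate}[label={\rm(Q\arabic*)}]
\item Can a simply connected surface over a number field which is not of general type
contain only finitely many rational curves?
\item If the rational points of an elliptic surface over a number field are Zariski dense,
must the surface have a multisection of genus $0$ or $1$?
\end{enumerate}

A simply connected minimal surface which is not of general type is rational, a $K3$ surface,
or an elliptic surface of Kodaira dimension one over $\PP^1$.
Chen, Gounelas and Liedtke \cite{CGL} completed the proof that every $K3$ surface in
characteristic $0$ contains infinitely many rational curves.
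In Kodaira dimension one, the closest earlier result is the following.

\begin{theorem}\label{Ulmer}{\rm (Ulmer \cite{Ul})}
On a very general complex elliptic surface over $\PP^1$ with a section and with $p_g\geq 2$,
the only rational curves are the section and the components of the singular fibers.
\end{theorem}

This theorem removes countably many subvarieties from the moduli space, so it gives no
surface over $\Qbar$. Nor does it cover the deformation classes with multiple fibers,
such as those of the Dolgachev surfaces.

On the arithmetic side, Campana's conjecture \cite{Ca} predicts that rational points are
potentially dense on every simply connected elliptic surface over a number field.
The geometric way to prove density is to find a rational or elliptic multisection and to
propagate its points by the group law of the fibers. This was done by Harris and Tschinkel
\cite{HT} and by Bogomolov and Tschinkel \cite{BT1}, \cite{BT2}.
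Question (Q2) asks whether such a multisection is always present when the points are dense.
A second method, due to Swinnerton-Dyer \cite{SD} and to Colliot-Th\'el\`ene, Skorobogatov
and Swinnerton-Dyer \cite{CSS2}, uses no multisection, but it assumes Schinzel's hypothesis
and the finiteness of Tate--Shafarevich groups. We know of no earlier example for which both
the density of rational points and the absence of these multisections were established.

We now state our results. A relatively minimal elliptic surface $X\to\PP^1$ is said to be of
type $(n;m_1,\ldots,m_r)$ if $\chi(\calO_X)=n$ and its multiple fibers have multiplicities
$m_1,\ldots,m_r\geq 2$. We allow $r=0$. Its Kodaira dimension is one if and only if the number
\begin{equation}\label{kappa}
\kappa=n-2+\sum_{j=1}^r\Bigl(1-\frac1{m_j}\Bigr)
\end{equation}
is positive. A multisection is a curve which dominates $\PP^1$.

\begin{theorem}\label{mainGeom}
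Let $(n;m_1,\ldots,m_r)$ be a type with $n\geq 1$ and $\kappa>0$.
\begin{enumerate}[label={\rm(\Alph*)}]
\item If $n=1$, there is an elliptic surface of this type over a number field on which the genus
$g$ of every multisection satisfies
$$2g-2\geq \kappa\cdot{\rm lcm}(m_1,\ldots,m_r)-1.$$
In particular $g\geq 1$, and $g\geq 2$ unless the multiplicities are
$(2,3)$, $(2,4)$, $(3,3)$ or $(2,2,2)$.
\item If $n\geq 2$, then for every $g_0$ there is an elliptic surface of this type over a
number field all of whose multisections have genus at least $g_0$.
\end{enumerate}
\end{theorem}

This answers (Q1) in every deformation class.

\begin{corollary}\label{classes}
Let $S$ be a simply connected minimal complex surface which is not of general type.
Then $S$ is deformation equivalent to a surface over a number field with only finitely many
rational curves if and only if $S$ has Kodaira dimension one.
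\end{corollary}

The next theorem shows that the answer to (Q2) is negative.

\begin{theorem}\label{mainArith}
For every even integer $k\geq 4$ there is an elliptic surface $X_k\to\PP^1$ over $\Q$
with the following properties.
\begin{enumerate}[label={\rm(\Alph*)}]
\item $X_k(\C)$ is simply connected, of Kodaira dimension one, and $p_g=k-1$.
Every multisection has genus at least $k/2-1$, and $X_k$ contains exactly $10k$ rational curves.
\item $X_k(\Q)$ is Zariski dense in $X_k$.
\end{enumerate}
For $X_6$ one can take the relatively minimal model, over the $t$-line, of the surface
$$x^2+1=A(t)\,y^2,\qquad x^2-1=31\,A(t+7)\,z^2,$$
where $A(t)=(t+1)(t+5)(t+17)(t+21)(t+65)(t+69)$.
\end{theorem}

\begin{corollary}\label{chains}
The surface $X_6$ has Zariski dense rational points, but the image of every rational map from
$\PP^1_{\C}$ or from a complex abelian variety to $X_6$ lies in a fiber.
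In particular, points on different fibers are not joined by any chain of such images.
\end{corollary}

Our surfaces have no section, and we do not decide whether the conclusion of
Theorem \ref{Ulmer} holds for some surface with a section over $\Qbar$.
We also do not exclude elliptic multisections for the four exceptional types in
Theorem \ref{mainGeom} (A). Of these, only $(1;2,3)$ is simply connected.

The proofs go as follows. A multisection is ramified at every multiple fiber, so that many
multiple fibers force its genus to be large (compare \cite{CSS1}).
A simply connected elliptic surface has at most two multiple fibers, which is not enough.
However, new multiple fibers can appear modulo a prime $p$ of bad reduction, at the points
where singular fibers collide. We arrange that the reduction is a torsor under a constant
elliptic curve with sufficiently many of them. Since the genus does not increase under
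reduction, a single prime then controls the multisections of all degrees (Section \ref{genus}).
The use of a degenerate reduction to exclude rational curves is in the spirit of
Koll\'ar \cite{Ko}. In Section \ref{torsors} we obtain such torsors, for every type, by gluing
$p$-adic pieces of Halphen surfaces.

For the density in Theorem \ref{mainArith} we follow the method of \cite{SD} and \cite{CSS2}
in a family where neither conjecture is needed (Section \ref{dense}).
Schinzel's hypothesis is replaced by the theorem of Green, Tao and Ziegler, as in the work of
Harpaz, Skorobogatov and Wittenberg \cite{HSW}; see also Koymans and Pagano \cite{KP} for its
combination with $2$-descent. The Jacobians of our fibers are congruent number curves, and the
finiteness of the Tate--Shafarevich group is replaced by a theorem of Tian, Yuan and Zhang
\cite{TYZ}, which extends work of Tian \cite{Ti} on Heegner points.

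\section{Preliminaries}\label{prelim}

\subsection{Elliptic surfaces}

We need the following facts from the classification of complex elliptic surfaces.

\begin{prop}\label{FM}{\rm (\cite[Ch.~I, Theorem 7.6 and Ch.~II, Theorem 2.3]{FM})}
Assume $n\geq 1$. Any two complex elliptic surfaces of type $(n;m_1,\ldots,m_r)$ are
deformation equivalent. They are simply connected if and only if $r\leq 1$, or $r=2$ and
$m_1,m_2$ are coprime.
\end{prop}

Let $\Omega$ be an algebraically closed field of characteristic $0$ and put $K=\Omega(t)$.
We write $K_b$ for the completion of $K$ at $b\in\PP^1(\Omega)$.
Let $E$ be an elliptic curve over $K$ whose relatively minimal model $J\to\PP^1$ has a singular
fiber. For $\xi\in\HH^1(K,E)$, let $X_\xi\to\PP^1$ be the relatively minimal model of the
corresponding torsor. If $L$ is the function field of a multisection of $X_\xi$, then the torsor
has an $L$-point, so $\xi$ vanishes in $\HH^1(L,E)$.

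\begin{prop}\label{OS}{\rm (Ogg, Shafarevich; see \cite[Ch.~V, \S\S 3--4]{CD})}

{\rm (i)} We have $\chi(\calO_{X_\xi})=\chi(\calO_J)$. The fiber of $X_\xi$ over $b$ is $m$ times
a curve of the same Kodaira type as $J_b$, where $m$ is the order of $\xi$ in $\HH^1(K_b,E)$.
If $J_b$ is of additive type, then $m=1$.

{\rm (ii)} If $J$ is rational, the map $\HH^1(K,E)\to\bigoplus_b\HH^1(K_b,E)$ is bijective.
\end{prop}

For a positive integer $M$ and a field $L\supset K$ we have the Kummer sequence
\begin{equation}\label{Kummer}
0\to E(L)/ME(L)\xrightarrow{\ \partial\ }\HH^1(L,E[M])\to\HH^1(L,E)[M]\to 0.
\end{equation}
If $\xi$ is the image of $\eta\in\HH^1(K,E[M])$, we also write $X_\eta$ for $X_\xi$.

Fix a primitive $M$-th root of unity $\zeta$. Consider a base on which $E[M]$ is constant,
a point $\tau\in E[M]$ and a unit $f$. We denote by $\tau\otimes f$ the image of the Kummer class
of $f$ under the homomorphism $\mu_M\to E[M]$, $\zeta\mapsto\tau$.
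It is additive in $\tau$ and multiplicative in $f$.

Suppose that $J_b$ is smooth, and let $\pi$ be a local parameter at $b$.
Then $E[M]$ is constant over $K_b$ and $E(K_b)$ is divisible. Hence we have isomorphisms
\begin{equation}\label{local}
E[M]\cong\HH^1(K_b,E[M])\cong\HH^1(K_b,E)[M],
\end{equation}
the first one being $\tau\mapsto\tau\otimes\pi$.
A class $\eta$ is unramified at $b$ if and only if it vanishes over $K_b$.

\subsection{Reduction of function fields}

Let $\C_p$ be the completion of an algebraic closure of $\Q_p$, and let $\F$ be its residue field.
We fix an embedding $\Qbar\subset\C_p$. Every finitely generated extension of $\Qbar$ embeds in
$\C_p$ over $\Qbar$. Therefore a lower bound for the genera of the multisections of a surface
over $\Qbar$ holds over $\C$ as soon as it holds over $\C_p$.

The Gauss norm on $\C_p(t)$ is given on polynomials by $|\sum a_it^i|=\max|a_i|$.
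Its residue field is $\F(t)$. The following inequality is classical, and it is also a
consequence of the semistable reduction theorem.

\begin{prop}\label{drop}{\rm (see \cite[\S 3]{GMP})}
Let $L$ be a finite extension of $\C_p(t)$, with an extension of the Gauss norm.
Then its residue field is a finite extension of $\F(t)$ whose genus is at most the genus of $L$.
\end{prop}

\subsection{Prime values of linear forms}

\begin{prop}\label{GTZ}{\rm (Green, Tao and Ziegler \cite[Corollary 1.9]{GT1}, \cite{GT2}, \cite{GTZ})}
Let $\psi_1,\ldots,\psi_d\in\Z[x,y]$ be polynomials of degree one whose linear parts have positive
coefficients and are pairwise non-proportional. Assume that no prime divides all values of
$\psi_1\cdots\psi_d$ on $\Z^2$. Then there are infinitely many pairs of positive integers at which
all $\psi_i$ take prime values.
\end{prop}

\subsection{Congruent numbers}

For an odd prime $\ell$ and an integer $a$ prime to $\ell$, let $[a/\ell]\in\F_2$ be $0$ if $a$ is
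a square modulo $\ell$ and $1$ otherwise. Consider a positive integer $N$ such that
\begin{equation}\label{shape}
\begin{array}{c}
\mbox{$N$ is squarefree, $N\equiv 7 \pmod 8$, and}\\
\mbox{exactly one prime factor of $N$ is congruent to $3$ modulo $4$.}
\end{array}
\end{equation}
Let $V$ be the $\F_2$-vector space of vectors $v=(v_\ell)$ indexed by the primes $\ell\mid N$,
and put ${\bf 1}=(1,\ldots,1)$. Define $\Lambda:V\to V$ by
\begin{equation}\label{Laplace}
(\Lambda v)_\ell=\sum_{\ell'\neq\ell}[\ell'/\ell]\,(v_\ell+v_{\ell'}).
\end{equation}
By quadratic reciprocity, $[\ell'/\ell]=[\ell/\ell']$ for all prime factors $\ell\neq\ell'$ of $N$.
Hence the coordinates of $\Lambda v$ add up to zero for every $v$.
The map $\Lambda$ is given by the R\'edei matrix of $\Q(\sqrt{-N})$. By R\'edei's theorem \cite{Re},
this field has no ideal class of order $4$ if and only if $\ker\Lambda=\{0,{\bf 1}\}$.

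\begin{prop}\label{TYZ}{\rm (Tian, Yuan and Zhang \cite[Theorem 1.2 and Corollary 1.4]{TYZ})}
Assume that $N$ satisfies {\rm (\ref{shape})} and that $\Q(\sqrt{-N})$ has no ideal class of
order $4$. Then the curve $Y^2=X^3-N^2X$ has infinitely many rational points.
\end{prop}

\begin{remark}
The general criterion of \cite{TYZ} gives this conclusion for a squarefree $N\equiv 7\pmod 8$
whenever $\sum\prod_i\#\,2{\rm Cl}(\Q(\sqrt{-d_i}))$ is odd. The sum is over the unordered
factorizations $N=d_0d_1\cdots d_s$ with all $d_i>1$ and with $d_i\equiv 1\pmod 8$ for $i>0$.
Under (\ref{shape}), the prime factors of $d_i$ for $i>0$ are all congruent to $1$ modulo $4$,
so $\Q(\sqrt{-d_i})$ has an ideal class of order $4$ by R\'edei's theorem.
Thus only the term with $s=0$ contributes modulo $2$.
\end{remark}

\section{Genera of multisections}\label{genus}

In this section $K=\C_p(t)$. We denote by $\hat K$ its completion for the Gauss norm and by
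$\calO$ the valuation ring of $\hat K$.

\begin{prop}\label{bound}
Let $E$ be an elliptic curve over $K$, let $M$ be prime to $p$, and let $\eta\in\HH^1(K,E[M])$.
Assume the following.
\begin{enumerate}[label={\rm(\alph*)}]
\item $E_{\hat K}$ extends to an elliptic curve $\calE$ over $\calO$ whose special fiber is the
base change to $\F(t)$ of an elliptic curve $E_0$ over $\F$. By Hensel's lemma we identify
$\calE[M]$ with the constant group $E_0[M]$.
\item Over $\hat K$ we have $\eta=\sum_i\tau_i\otimes(t-c_i)$, where $\tau_i\in E_0[M]$ has order
$e_i$, and the $c_i$ are integers of $\C_p$ with distinct residues $\bar c_i$.
\item The number $\delta=-2+\sum_i(1-1/e_i)$ is non-negative.
\end{enumerate}
Let $e$ be the least common multiple of the $e_i$.
Then the genus $g$ of every multisection of $X_\eta$ satisfies $2g-2\geq e\delta$.
\end{prop}

\begin{proof}
Let $L$ be the function field of a multisection. By (\ref{Kummer}), the restriction of $\eta$ to
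$L$ is $\partial P$ for some $P\in E(L)$. Extend the Gauss norm to $L$, and let $\calO_L$ be the
valuation ring of the completion. Its residue field is the function field of a smooth projective
curve $\Gamma$ over $\F$ with a finite morphism to $\PP^1$.
By Proposition \ref{drop}, it suffices to prove that $2g(\Gamma)-2\geq e\delta$.

The point $P$ extends to a point of $\calE(\calO_L)$. As $M$ and the $t-c_i$ are units in $\calO_L$,
both $[M]^{-1}(P)$ and $\sum\tau_i\otimes(t-c_i)$ are finite \'etale $E_0[M]$-torsors over $\calO_L$.
Their generic fibers are isomorphic by (b), and $\calO_L$ is normal, so they are isomorphic.
Passing to the special fibers, we obtain
\begin{equation}\label{reduced}
[M]^{-1}(\bar P)=\sum_i\tau_i\otimes(t-\bar c_i)\quad\mbox{in }\HH^1(\F(\Gamma),E_0[M]).
\end{equation}
By (a), the reduction $\bar P$ is a morphism $\Gamma\to E_0$. Since $[M]:E_0\to E_0$ is \'etale,
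the left hand side of (\ref{reduced}) is unramified at every point of $\Gamma$.
Let $x\in\Gamma$ be a point over $\bar c_i$, with ramification index $e_x$ and local parameter $\pi$.
Over the completion at $x$, the right hand side is $(e_x\tau_i)\otimes\pi$.
Therefore $e_i$ divides $e_x$.

Factor $\Gamma\to\PP^1$ as a purely inseparable morphism $\Gamma\to\Gamma'$ followed by a separable
morphism $\Gamma'\to\PP^1$ of degree $d$. Then $g(\Gamma')=g(\Gamma)$.
As $e_i$ is prime to $p$, all ramification indices of $\Gamma'$ over $\bar c_i$ are still divisible
by $e_i$. Hence $e_i$ divides $d$, and $\Gamma'$ has at most $d/e_i$ points over $\bar c_i$.
Now the Hurwitz formula and (c) give
$$2g(\Gamma')-2\geq -2d+\sum_i\Bigl(d-\frac d{e_i}\Bigr)=d\delta\geq e\delta. \qedhere$$
\end{proof}

\begin{remark}
The points $c_i$ need not support multiple fibers of $X_\eta$.
Condition (b) concerns only the field $\hat K$, which does not distinguish two points with the
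same residue: if $\bar c=\bar c'$, then $(t-c)/(t-c')$ is an $M$-th power in $\hat K$.
\end{remark}

\section{Construction of torsors}\label{torsors}

In this section we prove Theorem \ref{mainGeom} and Corollary \ref{classes}.
Let $M$ be a positive integer and let $p\geq 5$ be a prime which does not divide $M$.

\subsection{Halphen surfaces}

Consider the elliptic curve
$$E_1:\ y^2=x^3+x+u$$
over $\C_p(u)$. Its minimal model is a rational surface with singular fibers over $u=\infty$ and
over the roots of $27u^2+4$. Let $U_1\subset\PP^1$ be the complement of these three points and of
$u=0$. Let $E_0$ be the curve $y^2=x^3+x$ over $\F$, and let $\calA$ be the affinoid algebra of
the disc $|u|\leq|p|^{1/2}$.

The equation of $E_1$ defines an elliptic curve over the strictly henselian ring $W(\F)[[u]]$,
where $W(\F)$ is the ring of Witt vectors. This ring maps to $\calA$.
We thereby identify $E_1[M]$ over $\calA$ with the constant group $E_0[M]\cong(\Z/M\Z)^2$.

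\begin{lemma}\label{Halphen}
For every $\tau\in E_0[M]$ there is a class $\eta_\tau\in\HH^1(U_1,E_1[M])$ with the following
properties.

{\rm (i)} Its image in $\HH^1(\C_p(u)_b,E_1)$ vanishes for every $b\neq 0$.

{\rm (ii)} Its pullback to $\calA[1/u]$ is $\tau\otimes u$.
\end{lemma}

\begin{proof}
By Proposition \ref{OS} (ii) there is a unique $\xi\in\HH^1(\C_p(u),E_1)$ whose local class is
the image of $\tau\otimes u$ at $u=0$ and is zero elsewhere. It is killed by $M$, so it lifts to a
class $\eta_\tau\in\HH^1(\C_p(u),E_1[M])$. By (\ref{local}), this class is unramified on $U_1$ and
equals $\tau\otimes u$ over $\C_p((u))$. It satisfies (i) by construction.

The ring $\calA$ is a principal ideal domain. Its units have the form $c(1+h)$ with $c\in\C_p^*$
and $|h|<1$, and they are $M$-th powers. Hence $\HH^1(\calA[1/u],\mu_M)$ is generated by the class
of $u$, and the pullback of $\eta_\tau$ is $\tau'\otimes u$ for some $\tau'$.
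Restricting to $\C_p((u))$, we get $\tau'=\tau$.
\end{proof}

\subsection{Gluing}

Fix a type $(n;m_1,\ldots,m_r)$ with $n\geq 1$. Let $M_0$ be the least common multiple of the
$m_j$, with $M_0=1$ if $r=0$. From now on, $M=M_0$ if $n=1$, and $M$ is any multiple of $M_0$ if
$n\geq 2$. We also assume $p>n+r$.

\begin{lemma}\label{points}
There are elements $\tau_1,\ldots,\tau_{n+r}$ of $(\Z/M\Z)^2$ with sum zero such that
$\tau_1,\ldots,\tau_n$ have order $M$ and $\tau_{n+j}$ has order $m_j$ for $1\leq j\leq r$.
\end{lemma}

\begin{proof}
An element has order $M$ if and only if it is non-zero modulo every prime $\ell\mid M$.

Assume $n=1$. For each $\ell\mid M$, pick one index $j$ with $v_\ell(m_j)=v_\ell(M)$.
Choose the $\ell$-primary part of $\tau_{1+j}$ in the first factor $\Z/M\Z$, and those of the other
elements among $\tau_2,\ldots,\tau_{1+r}$ in the second factor, each of the required order.
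Then $\tau_1=-\tau_2-\cdots-\tau_{1+r}$ has order $M$.

Assume $n\geq 2$. Choose $\tau_3,\ldots,\tau_{n+r}$ of the required orders, and let $-\rho$ be
their sum. Since $\F_\ell^2$ has more than two elements, there is an element $\tau_1$ which differs
from both $0$ and $\rho$ modulo every $\ell\mid M$. Put $\tau_2=\rho-\tau_1$.
\end{proof}

We regard the $\tau_i$ as points of $E_0[M]$. Put
$$\varphi(t)=\sum_{i=1}^n\frac{p}{t-i},$$
and let $E$ be the elliptic curve $y^2=x^3+x+\varphi(t)$ over $\Qbar(t)$.
With $D=\prod_{i=1}^n(t-i)$, it has the equation $y^2=x^3+D^4x+D^6\varphi$.
This equation is minimal, because $D^6\varphi$ vanishes to order $5$ at each root of $D$.
Its coefficients have degrees $4n$ and $6n-1$.
Hence the relatively minimal model $J$ of $E$ has $\chi(\calO_J)=n$.

\begin{prop}\label{glue}
There is a class $\eta\in\HH^1(\Qbar(t),E[M])$ such that $X_\eta$ is of type $(n;m_1,\ldots,m_r)$
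and $\eta=\sum_{i=1}^{n+r}\tau_i\otimes(t-i)$ over $\hat K$.
\end{prop}

\begin{proof}
Let $U\subset\PP^1_{\Qbar}$ be the complement of the points $n+1,\ldots,n+r$ and of the points
over which $J$ has a singular fiber. Let $U^{\an}$ be the Berkovich space of $U_{\C_p}$.
We have
\begin{equation}\label{compare}
\HH^1(U,E[M])=\HH^1(U_{\C_p},E[M])=\HH^1(U^{\an},E[M])
\end{equation}
by the invariance of \'etale cohomology under extensions of algebraically closed fields and by
Berkovich's comparison theorem \cite[\S 7.5]{Be}. So we may construct $\eta$ analytically.
The Berkovich projective line is covered by the open sets
$$Z=\{\,|t-i|>|p|^{1/2}\ \mbox{for}\ i=1,\ldots,n\,\},\qquad
D_i=\{\,|t-i|<1\,\}\quad(1\leq i\leq n).$$
The discs $D_i$ are pairwise disjoint. The set $Z$ contains $\infty$, the points $n+1,\ldots,n+r$
and the Gauss point, whose completed residue field is $\hat K$.

On $Z$ we have $|\varphi|<|p|^{1/2}$. Hence $J$ has no singular fiber over $Z$, and $E[M]$ is
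identified with $E_0[M]$ there. On $Z\cap U^{\an}$ we take the class
$$\eta_Z=\sum_{i=2}^{n+r}\tau_i\otimes\frac{t-i}{t-1}.$$
Since $\sum\tau_i=0$, it equals $\sum_{i=1}^{n+r}\tau_i\otimes(t-i)$ away from $\infty$.

On $D_i$ we have
\begin{equation}\label{ondisc}
\varphi=\frac{p\,(1+h_i)}{t-i},\qquad
h_i=\sum_{1\leq j\leq n,\ j\neq i}\frac{t-i}{t-j},\qquad |h_i|<1.
\end{equation}
Thus $\varphi$ has no zero on $D_i$, and it maps $D_i\cap U^{\an}$ into $U_1^{\an}$.
On $D_i\cap U^{\an}$ we take the class $\varphi^*\eta_{-\tau_i}$ given by Lemma \ref{Halphen}.

The functions $p(1+h_i)$ and $t-j$ for $1\leq j\leq n+r$, $j\neq i$, are $M$-th powers on $D_i$,
by the binomial series. Using Lemma \ref{Halphen} (ii), we find that on $Z\cap D_i$
$$\varphi^*\eta_{-\tau_i}=-\tau_i\otimes\varphi=\tau_i\otimes(t-i)=\eta_Z.$$
By the Mayer--Vietoris sequence and (\ref{compare}), there is a class $\eta\in\HH^1(U,E[M])$
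which restricts to the chosen classes. Its restriction to the Gauss point is as asserted.

It remains to find the multiple fibers, which we may do over $\C_p$.
Suppose that two algebraic $E[M]$-torsors are analytically isomorphic on a punctured disc around a
point $b$. Then they are isomorphic over $\C_p(t)_b$. Indeed, the isomorphism is a section of a
finite cover of the punctured disc. It extends to the normalization of the disc in this cover,
because bounded analytic functions extend across $b$.

Hence for $b\in D_i$ the local class of $\eta$ is that of $\varphi^*\eta_{-\tau_i}$.
As $\varphi(b)\neq 0$, its image in $\HH^1(\C_p(t)_b,E)$ vanishes by Lemma \ref{Halphen} (i).
For $b\in Z$ the local class is that of $\eta_Z$. By (\ref{local}), its image has order $m_j$ if
$b=n+j$ and is zero at all other points of $Z$. We conclude by Proposition \ref{OS} (i).
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{mainGeom}}]
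The surface $X_\eta$ of Proposition \ref{glue} is defined over $\Qbar$, hence over a number field.
The Gauss norm of $\varphi$ is less than $1$, so condition (a) of Proposition \ref{bound} holds.
Condition (b) holds with $c_i=i$ because $p>n+r$. We have $e=M$ and
$$\delta=-2+n\Bigl(1-\frac1M\Bigr)+\sum_{j=1}^r\Bigl(1-\frac1{m_j}\Bigr)=\kappa-\frac nM.$$
Therefore, if $\kappa M\geq n$, every multisection satisfies
\begin{equation}\label{final}
2g-2\geq\kappa M-n.
\end{equation}
If $n\geq 2$, we can take $M$ arbitrarily large, and this proves (B).

If $n=1$, then $\kappa M_0$ is a positive integer, so (\ref{final}) applies with $M=M_0$.
It gives $g\geq 2$ unless $\kappa M_0=1$. For $r\geq 3$ we have $\kappa\geq 1/2$, with equality only
for $(2,2,2)$, and this is the only solution. For $r=2$, write $(m_1,m_2)=(da,db)$ with $a,b$ coprime.
The equation becomes $dab-a-b=1$, and its solutions give $(2,3)$, $(2,4)$ and $(3,3)$.
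This proves (A).
\end{proof}

\begin{proof}[Proof of Corollary {\rm \ref{classes}}]
Suppose that $S$ has Kodaira dimension one. As $S$ is simply connected, the base of its elliptic
fibration is $\PP^1$ and $\chi(\calO_S)=1+p_g\geq 1$. By Theorem \ref{mainGeom} and
Proposition \ref{FM}, it is deformation equivalent to a surface over a number field without rational
multisections. The rational curves on that surface are components of its singular fibers.
Otherwise $S$ is rational or a $K3$ surface, and so are its deformations.
These contain infinitely many rational curves, by \cite{CGL} in the $K3$ case.
\end{proof}

\section{Surfaces with dense rational points}\label{dense}

In this section we prove Theorem \ref{mainArith} and Corollary \ref{chains}.

\subsection{The surfaces $X_k$}

Let $k\geq 4$ be even. We make three choices, in this order.
\begin{enumerate}[label={\rm(\roman*)}]
\item Distinct positive odd integers $c_1,\ldots,c_k$ such that $v_2(c_i-c_j)$ is even for $i\neq j$.
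For example, one can take odd sums of distinct powers of $4$.
\item An odd prime $p$ such that $c_1,\ldots,c_k$ are distinct modulo $p$.
We put $c_{k+i}=c_i+p$ for $1\leq i\leq k$. These integers are even.
\item A prime $q\equiv 7\pmod 8$ such that $c_1,\ldots,c_{2k}$ are distinct modulo $q$.
\end{enumerate}
For $k=6$ we may take $(c_1,\ldots,c_6)=(1,5,17,21,65,69)$, $p=7$ and $q=31$.
Indeed, the residues of $c_1,\ldots,c_6$ modulo $7$ are $1,5,3,0,2,6$, and those of
$c_1,\ldots,c_{12}$ modulo $31$ are
$$1,\ 5,\ 17,\ 21,\ 3,\ 7,\ 8,\ 12,\ 24,\ 28,\ 10,\ 14.$$

Put
$$A(t)=\prod_{i=1}^k(t+c_i),\qquad B(t)=A(t+p),\qquad G=qAB.$$
Let $X_k\to\PP^1$ be the relatively minimal model over $\Q$ of the genus one curve
\begin{equation}\label{surface}
x^2+1=A\,y^2,\qquad x^2-1=qB\,z^2.
\end{equation}

Consider the elliptic curve $E:Y^2=(X-G)X(X+G)$. As usual \cite[Proposition X.1.4]{Si},
we identify $\HH^1(\,\cdot\,,E[2])$ with the group of triples of square classes with trivial product,
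so that $\partial(X,Y)=(X-G,X,X+G)$. For $X=Gx^2$, the equations (\ref{surface}) read
$$X-G=A\,(qBz)^2,\qquad X+G=qB\,(Ay)^2.$$
Thus (\ref{surface}) is the $2$-covering of $E$ with class
\begin{equation}\label{class}
\eta=(A,\ G,\ qB).
\end{equation}

\begin{proof}[Proof of Theorem {\rm \ref{mainArith} (A)}]
The polynomial $G$ has $2k$ simple roots. Hence the minimal model of $E$ has $2k$ fibers of type
${\rm I}_0^*$, no other singular fiber, and $\chi=k$. Since $k$ is even, $\eta$ is unramified
outside the roots of $G$, including at $\infty$. By (\ref{local}) and Proposition \ref{OS} (i),
the surface $X_k$ has no multiple fibers and has the same singular fibers as the model of $E$.
So it is simply connected by Proposition \ref{FM}, with $p_g=k-1$ and $\kappa=k-2>0$.

We apply Proposition \ref{bound} at the prime $p$, with $M=2$. As $B\equiv A\pmod p$, the quotient
$B/A$ is a square in $\hat K$, and so is the constant $q$. Hence $G$ is a square in $\hat K$, and
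$E_{\hat K}$ is the constant curve $Y^2=X^3-X$. Over $\hat K$ we have
$$\eta=(A,1,A)=\sum_{i=1}^k\tau\otimes(t+c_i)$$
for a point $\tau$ of order $2$. By (ii), the proposition applies with $e=2$ and $\delta=k/2-2$.
Every multisection therefore satisfies $2g-2\geq k-4$.
In particular, the rational curves on $X_k$ are the $5\cdot 2k$ components of the singular fibers.
\end{proof}

\subsection{Choice of fibers}

Let $R$ be the product of the odd primes which divide some $c_i-c_j$ with $1\leq i<j\leq 2k$.
By (iii), $q$ does not divide $R$. We call a pair of positive integers $(\alpha,\beta)$
admissible if
\begin{equation}\label{cong}
\begin{array}{ll}
\alpha\equiv 1\pmod{8R},\qquad & \alpha\equiv -1\pmod q,\\
\beta\equiv 4\pmod 8, & \beta\equiv 0\pmod{qR},
\end{array}
\end{equation}
and if the $2k$ numbers $\ell_i=\alpha+c_i\beta$ are prime.

\begin{lemma}\label{many}
The ratio $\alpha/\beta$ takes infinitely many values on admissible pairs.
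\end{lemma}

\begin{proof}
Put $Q=8qR$ and fix a positive solution $(\alpha_0,\beta_0)$ of (\ref{cong}).
We apply Proposition \ref{GTZ} to $\psi_i=(\alpha_0+Qx)+c_i(\beta_0+Qy)$.
Modulo a prime dividing $Q$, all values of $\psi_i$ are congruent to $\alpha_0$, which is a unit.
Modulo any other prime we can solve $\alpha_0+Qx\equiv 1$ and $\beta_0+Qy\equiv 0$, and then
$\psi_i\equiv 1$ for all $i$. Hence there are infinitely many admissible pairs.
They satisfy $\gcd(\alpha,\beta)=1$ because $\ell_1$ and $\ell_2$ are distinct primes.
So their ratios are distinct.
\end{proof}

Fix an admissible pair, and put
$$a=\ell_1\cdots\ell_k=\beta^kA(\alpha/\beta),\qquad
b=\ell_{k+1}\cdots\ell_{2k}=\beta^kB(\alpha/\beta),\qquad N=qab.$$
By (\ref{cong}) we have $\ell_i\equiv 5\pmod 8$ for $i\leq k$ and $\ell_i\equiv 1\pmod 8$ for $i>k$.
Since $k$ is even, $N$ satisfies (\ref{shape}). Let $w\in V$ be the vector with $w_\ell=[2/\ell]$.
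Then $w_\ell=1$ exactly for the $k$ primes dividing $a$.

\begin{lemma}\label{Redei}
The map $\Lambda$ of {\rm (\ref{Laplace})} satisfies $\ker\Lambda=\{0,{\bf 1}\}$ and $\Lambda w=w$.
\end{lemma}

\begin{proof}
Since $\ell_j\equiv -1\pmod q$, we have $[q/\ell_j]=[\ell_j/q]=1$ for all $j$.

We claim that $[\ell_i/\ell_j]$ takes the same value for all $i\neq j$.
We have $\ell_i\equiv(c_i-c_j)\beta\pmod{\ell_j}$. Let us first check that $c_i-c_j$ is a square
modulo $\ell_j$. The sign does not matter, as $\ell_j\equiv 1\pmod 4$.
An odd prime factor $\ell$ of $c_i-c_j$ divides $R$, so $\ell_j\equiv 1\pmod\ell$ and
$[\ell/\ell_j]=0$. Finally, $[2/\ell_j]=0$ if $j>k$, while $v_2(c_i-c_j)$ is even if $j\leq k$,
by (i) and (ii). Next, $\beta'=\beta/4$ is odd and positive, and reciprocity for the Jacobi
symbol gives
$$\Bigl(\frac{\beta}{\ell_j}\Bigr)=\Bigl(\frac{\ell_j}{\beta'}\Bigr)=\Bigl(\frac{\alpha}{\beta'}\Bigr).$$
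This does not depend on $j$, which proves the claim.

We do not control the common value, but the lemma holds in both cases. If the value is $0$, then
$$(\Lambda v)_{\ell_j}=v_{\ell_j}+v_q,\qquad(\Lambda v)_q=\sum_{j=1}^{2k}v_{\ell_j}.$$
If the value is $1$, then, as $N$ has $2k+1$ prime factors,
$$(\Lambda v)_\ell=v_\ell+\sum_{\ell'\mid N}v_{\ell'}\qquad\mbox{for all }\ell\mid N.$$
In either case the kernel consists of the constant vectors.
Moreover $\Lambda w=w$, because $w_q=0$ and $w$ has an even number of non-zero coordinates.
\end{proof}

\subsection{Descent}

Let $E_N$ be the curve $Y^2=(X-N)X(X+N)$ over $\Q$.
The linear equations in the next proof are those of Monsky \cite{Mo}.

\begin{lemma}\label{descent}
There are infinitely many $P\in E_N(\Q)$ with $\partial P=(a,N,qb)$.
\end{lemma}

\begin{proof}
By Lemma \ref{Redei}, R\'edei's theorem and Proposition \ref{TYZ}, the group $E_N(\Q)$ has positive
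rank. Hence $E_N(\Q)/2E_N(\Q)$ has order at least $8$, and there is a point $P$ whose class
$\partial P=(d_1,d_2,d_3)$ does not lie in $\partial E_N[2]$.
We take the $d_i$ to be squarefree integers. They divide $2N$.
The classes of the points of order $2$ are
\begin{equation}\label{torsion}
\begin{array}{c}
\partial(0,0)=(-N,-1,N),\qquad \partial(N,0)=(2,N,2N),\\[1mm]
\partial(-N,0)=(-2N,-N,2).
\end{array}
\end{equation}
After adding $(0,0)$ to $P$ if necessary, we may assume that the $d_i$ are positive.
If $v_2(X)\neq 0$, then $v_2(X-N)=v_2(X+N)$. Hence $v_2(X)$ is always even, so $d_2$ is odd and
$d_1\equiv d_3\pmod 2$. After adding $(N,0)$ if necessary, we may assume that $d_1$ and $d_3$ are
positive divisors of $N$.

Define $x,y\in V$ by $x_\ell=v_\ell(d_1)$ and $y_\ell=v_\ell(d_3)$. Let $\ell$ be a prime factor
of $N$. The group $E_N(\Q_\ell)/2E_N(\Q_\ell)$ has order $4$, and the classes (\ref{torsion}) are
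distinguished from each other and from the trivial class by their $\ell$-adic valuations.
Hence $\partial P$ agrees over $\Q_\ell$ with the class of a point of $E_N[2]$.
By inspection of (\ref{torsion}), this means that modulo squares in $\Q_\ell^*$
$$d_1\equiv(-N)^{x_\ell}\,2^{x_\ell+y_\ell},\qquad d_3\equiv N^{y_\ell}\,2^{x_\ell+y_\ell}.$$
Up to a square, $d_1N^{x_\ell}$ is the $\ell$-adic unit
$\prod_{\ell'\neq\ell}\ell'^{\,x_\ell+x_{\ell'}}$, and similarly for $d_3N^{y_\ell}$. Therefore
\begin{equation}\label{Monsky}
(\Lambda x)_\ell=w_\ell(x_\ell+y_\ell)+[-1/\ell]\,x_\ell,\qquad
(\Lambda y)_\ell=w_\ell(x_\ell+y_\ell).
\end{equation}
Adding the two equations gives $(\Lambda(x+y))_\ell=[-1/\ell]\,x_\ell$.
The left hand sides add up to zero, and $[-1/\ell]=1$ only for $\ell=q$.
Hence $x_q=0$ and $\Lambda(x+y)=0$. By Lemma \ref{Redei}, $x+y$ is $0$ or ${\bf 1}$.

If $x+y=0$, then $\Lambda x=0$ by (\ref{Monsky}). As $x_q=0$, we get $x=y=0$, contrary to the
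choice of $P$. So $x+y={\bf 1}$, and (\ref{Monsky}) gives $\Lambda x=w=\Lambda w$.
As $x_q=w_q=0$, it follows that $x=w$. Thus $d_1=a$, $d_3=qb$ and $d_2=N$.
All points of the infinite set $P+2E_N(\Q)$ have this class.
\end{proof}

\begin{proof}[Proof of Theorem {\rm \ref{mainArith} (B)}]
Let $(\alpha,\beta)$ be admissible. Since $\beta^k$ is a square, (\ref{class}) shows that the fiber
of $X_k$ over $t=\alpha/\beta$ is the $2$-covering of $E_N$ with class $(a,N,qb)$.
It has infinitely many rational points by Lemma \ref{descent}.
By Lemma \ref{many}, the Zariski closure of $X_k(\Q)$ therefore contains infinitely many fibers.
Hence it is equal to $X_k$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm \ref{chains}}]
By Theorem \ref{mainArith}, every curve of genus at most $1$ on $X_6$ lies in a fiber.
So it suffices to recall that a smooth projective variety $Y$ dominated by an abelian variety $T$
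does not have positive Kodaira dimension, since this rules out both $X_6$ and the curves of genus
at least $2$ as images. Two non-zero $m$-canonical forms on $Y$ pull back to non-zero global
sections of the trivial vector bundle $(\Omega_T^{\dim Y})^{\otimes m}$.
These sections are constant and generically proportional, so the ratio of the two forms is constant.
\end{proof}

\end{document}
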